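\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\varGamma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\so}{\mathcal S_0}
\newcommand{\LL}{\mathcal L}
\newcommand{\tv}{\tilde v}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\graph}{graph}

\begin{document}
\title[Prescribed $H_k$-curvature]{Closed hypersurfaces of prescribed $H_k$-curvature in Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1\le k\le n$ we find closed space-like hypersurfaces of prescribed $H_k$-curvature in globally hyperbolic manifolds, given barriers and a strictly convex function. The underlying curvature estimate also holds in Riemannian manifolds, and the right-hand side may depend on the normal.
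\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $N$ be a Lorentzian manifold of dimension $n+1\ge3$, $\Omega\subset N$ an open precompact set, and $F$ a smooth symmetric function on an open convex cone $\C\subset\R^n$. We ask for a closed space-like hypersurface $M\subset\bar\Omega$ that is \emph{admissible}, i.e.\ has its principal curvatures in $\C$, and solves
\begin{equation}\label{eq}
F_{|_M}=f(x,\nu),
\end{equation}
where $\nu$ is the past directed unit normal. The basic examples are the elementary symmetric polynomials $H_k$ on the G{\aa}rding cones $\C_k=\{H_1>0,\dots,H_k>0\}$.

Gerhardt \cite[Theorem 0.2]{G1} solved this problem for $f=f(x)$ and $F$ in his class $(K^*)$, assuming barriers and a strictly convex function. That class lives on the positive cone $\C_+=\C_n$; it contains $H_n$ but no other $H_k$. He went on to treat $f=f(x,\nu)$ in \cite{G3} and $F=H_2$ in \cite{G2}. The case $F=H_1$ goes back to \cite{G0,Ba}. For the Dirichlet problem in Minkowski space see \cite{By,U1} for $k=2$ and \cite{RW1} for $k=n-1$.

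The obstacle for the other $k$ is the curvature estimate. Even when $f=f(x)$, the Lorentzian Gau{\ss} equation produces the bad term which in Euclidean space arises from a dependence of $f$ on $\nu$. Guan, Li and Li \cite[Remark 3.5]{GLL} asked whether the Euclidean estimate holds for general $f(x,\nu)$. It was proved for $k=2$ and for convex solutions in \cite{GRW}, and for $k=n-1,n-2$ in \cite{RW1,RW2}. Recently Yan \cite{Yan} proved it for $k\ge n/2$, and independently Yang \cite{Yang} for $k>n/2$. To our knowledge the range $3\le k<n/2$ has been open in both signatures. We shall treat all $k$.

Assume that $N$ is smooth, connected and globally hyperbolic with a compact Cauchy hypersurface $\so$, so that $N=\R\times\so$ with metric
\[
e^{2\psi}\{-(dx^0)^2+\sigma_{ij}(x^0,x)dx^idx^j\}.
\]
Let $\Omega=\{u_1<x^0<u_2\}$, where $u_1<u_2$ and the $M_i=\graph u_i$ are space-like and of class $C^2$. Closed, connected, achronal space-like hypersurfaces are always such graphs, cf.\ \cite[Proposition 2.5]{G1}. Let $f>0$ be of class $C^{2,\alpha}$ on the past directed time-like vectors over a neighbourhood of $\bar\Omega$. If $F=H_k$ with $k<n$, we require for unit vectors $\nu$ that
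\begin{equation}\label{growth}
f+\nn{f_x}+\nn\nu\,\nn{f_\nu}\le c\,\nn\nu^k,
\end{equation}
where $\nn\cdot$ is a Riemannian reference norm. This is automatic if $f=f(x)$, and for $k=2$ it is the growth condition of \cite{G2}.

\begin{definition}
$M_2$ is an \emph{upper barrier} if it is admissible and satisfies $F\ge f$. $M_1$ is a \emph{lower barrier} if $F\le f$ at all its admissible points, of which there may be none. A function $\chi\in C^2(\bar\Omega)$ is \emph{strictly convex} if $\chi_{\alpha\beta}\ge c_0\bar g_{\alpha\beta}$ with $c_0>0$.
\end{definition}

\begin{thm}\label{main}
Let $F=H_k$, $1\le k\le n$, or $F\in(K^*)$. Suppose that $M_1$ is a lower and $M_2$ an upper barrier, and that $\bar\Omega$ carries a strictly convex function. Then \eqref{eq} has an admissible solution $M\subset\bar\Omega$ which is a $C^{4,\alpha}$ graph over $\so$.
\end{thm}

The main step works in either signature. We write $\sigma=\langle\nu,\nu\rangle=\pm1$.

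\begin{thm}\label{est}
Let $N$ be Riemannian or Lorentzian, $\bar\Omega\subset N$ compact, $\chi\in C^2(\bar\Omega)$ strictly convex, and $\eta$ a smooth vector field near $\bar\Omega$ with $\langle\eta,\eta\rangle=\sigma$. Let $F=H_k$, $1\le k\le n$, or $F\in(K^*)$. If $M\subset\bar\Omega$ is a closed, space-like, admissible $C^4$ solution of \eqref{eq} with
\[
0<\theta\le\sigma\langle\nu,\eta\rangle\le\theta^{-1},
\]
then its principal curvatures are bounded by a constant depending only on $N,\bar\Omega,\chi,\eta,\theta,F$ and on a bound for $\log f$ and its first two derivatives at the points $(x,\nu)$ of $M$.
\end{thm}

With $N=\R^{n+1}$, $\eta=x/|x|$ and $\chi=|x|^2$, this answers the question of Guan, Li and Li for closed star-shaped hypersurfaces and all $k$.

One might hope to drop the convex function in Theorem \ref{main}, or to replace $(K^*)$ by the larger class $(K)$, a question left open in \cite{G1}. Neither is possible.

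\begin{thm}\label{sharp}
In each of the following cases there are $N$, a smooth $f=f(x)>0$ and smooth barriers such that no admissible $C^2$ graph in $\bar\Omega$ solves \eqref{eq}.
\begin{enumerate}
\item[(i)] $F=H_k$, $3\le k\le n$, and no strictly convex function is required.
\item[(ii)] $F\in(K)$ and $F(s,1,\dots,1)$ stays bounded as $s\to\infty$, e.g.\ $F=H_n/H_l$, $1\le l<n$. Here a strictly convex function exists.
\end{enumerate}
\end{thm}

\begin{rem}
We do not decide whether $\chi$ is needed for $k=2$, nor what happens for those $F\in(K)\setminus(K^*)$ for which $F(s,1,\dots,1)$ is unbounded.
\end{rem}

The proofs in \cite{Yan,Yang} rest on a concavity inequality on all of $\C_k$, which is the source of the restriction on $k$. We need such an inequality only near the positive cone, where results of this type are due to Lu \cite{Lu} and to Dong, Xu and Zhang \cite{DXZ}. The new point is that a suitable test function can have a large maximum only at almost convex points. We deduce this from a Liouville theorem for Lipschitz solutions of $H_k=0$. The combination of a blow-up with a Liouville theorem is modelled on the gradient estimates of \cite{DK,Sz}, where the limits are bounded functions.

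Section \ref{S1} contains the algebra of the curvature functions, and Section \ref{S2} the geometric formulas and the tools we quote. The Liouville theorem is proved in Section \ref{S3}. The gradient and curvature estimates follow in Sections \ref{S4} and \ref{S5}, the existence proof in Section \ref{S6}, and the counterexamples in Section \ref{S7}.

\section{Curvature functions}\label{S1}

We order $\ka_1\ge\dots\ge\ka_n$, write $(\ka|i)$ for $\ka$ without its $i$-th component, and put $\one=(1,\dots,1)$, $H=H_1$, $\hat F=\log F$. Subscripts on $F$ and $\hat F$ denote partial derivatives. Viewed as a function of symmetric matrices, $\hat F$ satisfies at a diagonal matrix
\begin{equation}\label{second}
\hat F^{ij,rs}\xi_{ij}\xi_{rs}=\hat F_{ij}\xi_{ii}\xi_{jj}+\sum_{i\ne j}\frac{\hat F_i-\hat F_j}{\ka_i-\ka_j}\,\xi_{ij}^2 .
\end{equation}

\begin{definition}[\cite{G1}]
Let $F\in C^\infty(\C_+)\cap C^0(\bar\C_+)$ be symmetric, homogeneous of degree $d_0>0$, zero on $\partial\C_+$, and let $F_i>0$. It is of class $(K)$ if
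\begin{equation}\label{K}
\hat F^{ij,rs}\xi_{ij}\xi_{rs}\le-\hat F^{ir}(h^{-1})^{js}\xi_{ij}\xi_{rs}
\end{equation}
at every positive definite $h$. It is of class $(K^*)$ if moreover $\sum F_i\ka_i^2\ge\e_0FH$ for some $\e_0>0$.
\end{definition}

We use the following standard facts, cf.\ \cite{CNS,HS,Yang}. The cone $\C_k$ is convex, contains $\C_+$, and has closure $\{H_1\ge0,\dots,H_k\ge0\}$. On it $H_k^{1/k}$ is concave and increasing, $(\ka|i)\in\C_{k-1}$, and $\ka_1H_{k-1}(\ka|1)\ge\frac knH_k$. The quotient $H_k/H_{k-1}$ is concave and non-decreasing on $\C_{k-1}$.

Hence, for $F=H_k$ as well as for $F\in(K^*)$, the function $\hat F$ is concave, $0<\hat F_1\le\dots\le\hat F_n$, $|\ka|\le c\ka_1$, and
\begin{equation}\label{ST}
S:=\sum\hat F_i\ka_i^2\ge\e_0\ka_1,\qquad T:=\sum\hat F_i\ge d_0\,(F(\one)/F)^{1/d_0},
\end{equation}
where $d_0$ is the degree of $F$.

\begin{lem}\label{cone}
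Let $\ka\in\bar\C_k$ have a negative component. Then:
\begin{enumerate}
\item[(i)] At least $k$ components are positive.
\item[(ii)] If $H_k(\ka)=0$, then $H_{k-1}(\ka|j)>0$ for all $j$.
\item[(iii)] If $t>0$ and $\ka_i+t\le0$, then $\ka+te_i-ct\one\in\bar\C_k$, where $c=c(n)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $P$ be the set of indices of the positive components. Raise all negative components but one to zero. The new vector lies in $\bar\C_k$ and has $H_{|P|+1}<0$, so $|P|\ge k$.

(ii) If $H_{k-1}(\ka|j)=0$, then also $H_k(\ka|j)=0$. A real-rooted polynomial with non-zero constant term cannot have two consecutive vanishing coefficients below its degree. Thus $(\ka|j)$ has at most $k-2$ non-zero components, contrary to (i).

(iii) By (i) the indicator vector $\one_P$ lies in $\C_k$. Hence $\ka+\frac t{|P|}\one_P-ct\one\in\bar\C_k$ for small $c$. Now move the amount $t/|P|$ from each component $j\in P$ to the $i$-th one. Since $\ka_i+t\le0<\ka_j$, each move gives a convex combination of the previous vector and one of its permutations. So we stay in $\bar\C_k$.
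\end{proof}

\begin{lem}\label{proj}
Let $X,Y$ be symmetric matrices, $X$ with eigenvalues in $\bar\C_k$. Let $e$ be a unit vector with $X(e,e)\le-G<0$, and suppose that
\[
Y(b,b)\ge X(b+\tau e,b+\tau e)\qquad\forall\,b\in\R^n,\ \tau\in\R.
\]
Then $Y-cGI$ has its eigenvalues in $\bar\C_k$, where $c=c(n)>0$.
\end{lem}

\begin{proof}
Maximizing over $\tau$ gives the form $\tilde X=X+Xe\otimes Xe/|X(e,e)|$, which satisfies $X\le\tilde X\le Y$ and $\tilde Xe=0$. Let $\lambda_i\le\mu_i$ be the ordered eigenvalues of $X$ and $\tilde X$, and let $V\perp e$ be the negative eigenspace of $\tilde X$. Then
\[
\sum\min(\lambda_i,0)\le\operatorname{tr}X_{|_{V\oplus\R e}}\le\sum\min(\mu_i,0)-G .
\]
Hence $\lambda_i+G/n\le\min(\mu_i,0)$ for some $i$, and Lemma \ref{cone} (iii) applies with $t=G/n$.
\end{proof}

The next lemma is a variant of \cite[Section 3]{DXZ}. We prove the form we need by adapting an identity of Huisken and Sinestrari \cite{HS}.

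\begin{lem}\label{conc}
Let $F=H_k$ or $F\in(K^*)$, $0\ne\ka^0\in\partial\C\cap\bar\C_+$, and $\delta>0$. For all $\ka\in\C$ close to $\ka^0$ and all $\xi\in\R^n$,
\begin{equation}\label{concineq}
-\hat F_{ij}\xi_i\xi_j+\ka_1^{-1}\sum_{i>1}\hat F_i\xi_i^2\ge(1-\delta)\ka_1^{-1}\hat F_1\xi_1^2 .
\end{equation}
\end{lem}

\begin{proof}
For $F\in(K^*)$, in particular for $H_n$, this follows from \eqref{K}. Let $F=H_k$, $k<n$, and normalize $\ka_1=1$. The number $r$ of positive components of $\ka^0$ satisfies $1\le r\le k-1$; put $m=k-r$. Write $x=(z,y)$ with $z=(\ka_2,\dots,\ka_r)$ and $y=(\ka_{r+1},\dots,\ka_n)$. The index $j$ will run from $r+1$ to $n$, and $o(1)$ refers to $\ka\to\ka^0$, uniformly in $\xi$. Set
\[
A=H_{k-1}(x),\qquad q=-H_k(x)/A,\qquad w=\ka_1-q,
\]
so that $F=Aw$ and $w>0$. For $i>1$ the functions
\[
D_i=A/\partial_iA=\ka_i+H_{k-1}(x|i)/H_{k-2}(x|i)
\]
are positive and concave in $x\in\C_{k-1}$, and
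\begin{equation}\label{ratio}
F_i/F_1=1+(1-\ka_i)/D_i .
\end{equation}
Raising all components of $y$ to $|y|$ in the monotone quotient shows that $D_j\le c|y|=o(1)$.

\emph{Step 1.} We claim that
\begin{equation}\label{division}
q=\gamma+\sum_jc_j\psi_j,\qquad\psi_j=\ka_j^2/D_j,
\end{equation}
where $\gamma,c_j$ are smooth in a full neighbourhood of $(\ka^0|1)$, and $\gamma=0$, $c_j=\beta:=\frac1{m+1}$ on $\{y=0\}$.

With $\alpha_s=H_{r-1-s}(z)$ we have $\alpha_0>0$ and
\[
A=\sum_{s\ge0}\alpha_sH_{m+s}(y),\qquad H_k(x)=\sum_{s\ge0}\alpha_sH_{m+1+s}(y).
\]
For $t\ge1$ and $p_s=\sum_j\ka_j^s$, Newton's identities read
\[
\sum_j\ka_j^{t+1}\partial_jH_l(y)=(-1)^t(l+t)H_{l+t}(y)+\sum_{s=1}^t(-1)^{t-s}p_sH_{l+t-s}(y).
\]
Put $B_0=A$ and $B_t=\sum_j\ka_j^{t+1}\partial_jA$ for $1\le t\le n-k$. Then $(B_0,\dots,B_{n-k})$ arises from $(H_m(y),\dots,H_{n-r}(y))$ by applying a square matrix that is polynomial in $x$. On $\{y=0\}$ this matrix is upper triangular, with diagonal entries $\alpha_0$ and $(-1)^t(m+t)\alpha_0$. Inverting it, we obtain $H_k(x)=\sum\gamma_tB_t$ with smooth $\gamma_t$, and $\gamma_0=0$, $\gamma_1=-\beta$ on $\{y=0\}$. Division by $A$ gives \eqref{division}.

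Since $q<1$, the sum $\Psi=\sum\psi_j$ is bounded, and $q=\beta\Psi+o(1)$.

\emph{Step 2.} Let dots denote derivatives along the line through $\ka$ in direction $\xi$, and let $\zeta_j=\xi_j-\ka_j\dot D_j/D_j$. By the concavity of $D_j$,
\[
\dot\psi_j=\frac{\ka_j}{D_j}(\xi_j+\zeta_j),\qquad\ddot\psi_j\ge\frac{2\zeta_j^2}{D_j}.
\]
Put $U=\sum_j\zeta_j^2/D_j$, $V=\sum_j\xi_j^2/D_j$, $Z=\sum_{i=2}^r\xi_i^2$ and $\mathcal N^2=U+V+Z$. Then $\xi_j=o(\mathcal N)$. As $\gamma$ and $c_j$ are constant on $\{y=0\}$, their first derivatives along the line are $o(\mathcal N)$ and their second derivatives are $o(\mathcal N^2)$. Therefore
\[
|\dot q|\le\beta\Psi^{1/2}(U^{1/2}+V^{1/2})+o(\mathcal N),\qquad\ddot q\ge2\beta U-o(\mathcal N^2).
\]
By \eqref{ratio},
\[
\mathcal E:=\ddot q+\sum_{i>1}\frac{F_i}{F_1}\xi_i^2\ge(1-o(1))(2\beta U+V+Z).
\]
Since $\beta\le\frac12$, the Schwarz inequality yields
\[
\dot q^2\le\big((\tfrac12+\beta)\beta\Psi+o(1)\big)\mathcal E\le(q+o(1))\mathcal E.
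\]
Using it once more, together with $w+q=1$, we get
\[
\xi_1^2=(\dot w+\dot q)^2\le(1+o(1))(\dot w^2/w+\mathcal E).
\]
Finally, $\hat F=\log A+\log w$, the function $\log A$ is concave, and $\hat F_1=1/w$. So the left-hand side of \eqref{concineq} is at least $\hat F_1(\dot w^2/w+\mathcal E)$.
\end{proof}

\section{Notations and preliminary results}\label{S2}

Our conventions are those of \cite[Section 2]{G1}: the Gau{\ss} formula and the Weingarten equation read $x_{ij}=-\sigma h_{ij}\nu$ and $\nu_i=h_i^lx_l$. We compute in orthonormal frames in which $h$ is diagonal. If $\nu$ ranges in a compact set, the Codazzi and Gau{\ss} equations give
\begin{equation}\label{codazzi}
\begin{aligned}
h_{ij;l}&=h_{il;j}+O(1),\\
h_{pp;ii}&=h_{ii;pp}+\sigma\ka_p\ka_i(\ka_p-\ka_i)+O(1+|h|).
\end{aligned}
\end{equation}
When two graphs in a Lorentzian manifold touch, the one lying in the past has the larger second fundamental form at the point of contact.

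Let $\eta$ be as in Theorem \ref{est}, and put $\tv=-\langle\nu,\eta\rangle$, $\eta_i=\langle\eta,x_i\rangle$, $\hat f=\log f$. In the Lorentzian case $\tv\ge1$ and $\sum\eta_i^2=\tv^2-1$.

\begin{lem}\label{tilt}
Let $M\subset\bar\Omega$ be an admissible solution of \eqref{eq}, and $\omega=\max(1,\tv)$. Then
\begin{align*}
\tv_i&=-\ka_i\eta_i+O(\omega^2),\\
\hat F^{ij}\tv_{ij}&=-\sigma\tv S-\sum\eta_l\hat f_l+O\Big(\omega^2\sum\hat F_i|\ka_i|+\omega^3T\Big),
\end{align*}
where $\hat f_l$ is the derivative of $\hat f(x,\nu(x))$ along $M$, and the constants depend only on $N$, $\bar\Omega$ and $\eta$.
\end{lem}

\begin{proof}
The vectors $\nu$ and $x_i$ have reference norm $O(\omega)$. Differentiate $\tv$ twice, and use $\nu_{ii}=\sum_lh_{li;i}x_l-\sigma\ka_i^2\nu$ and $\hat F^{ij}h_{ij;l}=\hat f_l$. Only the Codazzi term $\bar R(\nu,x_i,\eta^\top,x_i)$ in the Lorentzian case needs attention. A boost taking $\eta$ to $\nu$ stretches bivectors by at most $2\tv$. Hence $\nu\wedge x_i=O(\tv)$ and $\eta^\top\wedge x_i=\eta\wedge x_i-\tv\,\nu\wedge x_i=O(\tv^2)$, so the term is $O(\tv^3)$.
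\end{proof}

Besides the Evans--Krylov and Schauder estimates we quote four results.

\smallskip\noindent(A) \emph{Jensen's lemma} \cite[Lemma A.3]{CIL}. If a $C^{1,1}$ function has a local maximum at $z_0$, then every set of full measure contains points $z_i\to z_0$ at which its Hessian exists and is $\le o(1)I$.

\smallskip\noindent(B) \emph{Weak continuity of minors} \cite[Chapter 8]{Da}. If uniformly Lipschitz maps converge uniformly, then the minors of their Jacobians converge weakly.

\smallskip\noindent(C) \emph{The weak Harnack inequality} \cite{KS}. Let $\mathcal M^-$ be a minimal Pucci operator and $\rho\le1$. If $\phi\ge0$ is continuous and satisfies $\mathcal M^-(D^2\phi)-c|D\phi|\le c$ in $B_\rho$ in the viscosity sense, then
\[
\Big(\rho^{-n}\int_{B_{\rho/2}}\phi^p\Big)^{1/p}\le c'(\phi(0)+\rho^2),
\]
where $p,c'>0$ depend only on $n$, $c$ and the ellipticity constants.

\smallskip\noindent(D) \emph{The degree of Li} \cite{Li}. Consider a smooth second order operator on a closed manifold which is uniformly elliptic on the closure of a bounded open set $\mathcal O\subset C^{4,\alpha}$ and has no zero on $\partial\mathcal O$. It has a degree, which is invariant under homotopies of such operators. The degree vanishes if there is no zero in $\mathcal O$, and it is $\pm1$ if there is exactly one, with invertible linearization.

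\section{A Liouville theorem}\label{S3}

Equip $\R^{n+1}$ with the metric $|dx|^2+\sigma dt^2$. The graph $t=u(x)$ has metric $g_{Du}$, where $g_p=I+\sigma p\otimes p$, and second fundamental form $D^2u/\sqrt{1+\sigma|Du|^2}$. Its principal curvatures $\ka[u]$ are the eigenvalues of the Jacobian of the map
\begin{equation}\label{gaussmap}
x\mapsto Du/\sqrt{1+\sigma|Du|^2}.
\end{equation}

\begin{thm}\label{liou}
Let $u\in C^{1,1}_{\rm loc}(\R^n)$ satisfy $|Du|\le\theta_1$, where $\theta_1<1$ if $\sigma=-1$, and let $\ka[u]\in\partial\C_k$ almost everywhere. Then $u$ is the sum of a linear function and a convex function of at most $k-1$ linear coordinates.
\end{thm}

\begin{proof}
Let $K$ be the closure of $Du(\R^n)$. Let $\mathcal C_p$ be the cone of symmetric matrices whose eigenvalues with respect to $g_p$ lie in $\C_k$. For $|p|,|p'|\le\theta_1$ and $X\in\bar{\mathcal C}_p$ we have
\begin{equation}\label{conep}
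X\le aI\ \Longrightarrow\ |X|\le ca,\qquad\qquad X+c|p-p'|\,|X|\,I\in\bar{\mathcal C}_{p'} .
\end{equation}
Indeed, the trace of $X$ with respect to $g_p$ is non-negative, and the eigenvalues are Lipschitz functions of $p$.

\emph{Step 1.} We double the variables, in the manner of \cite{IL}. Fix $q\notin K$, let $\rho=\max_{p\in K}|p-q|$, and put
\[
\Phi(y,z)=q\cdot z+\rho|z|-u(y+z)+u(y)\ge0 .
\]
We claim that
\begin{equation}\label{calib}
\min_{|z|=R}\Phi(0,z)=o(R)\qquad(R\to\infty).
\end{equation}
Otherwise, since $u$ is Lipschitz, there are $\delta,r>0$ and arbitrarily large $R$ such that $\Phi(y,z)\ge\delta R$ for $|y|\le2rR$, $|z|=R$. Let $y_0\in\R^n$ be arbitrary. Choose such an $R\ge|y_0|/r$ and replace $u$ by $R^{-1}u(y_0+R\,\cdot)$. Then $\Phi\ge\delta$ for $|y|\le r$, $|z|=1$.

With $\ell=|z|$ and a large constant $a$ define
\[
\varrho=\sqrt\ell-2|y|^2/r^2,\qquad E=\delta e^{a(\varrho-1)},\qquad\varphi(y,\ell)=\ell\,(E-\delta e^{-2a}).
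\]
We shall show that $\Phi\ge\varphi$ for $|y|\le r$, $\ell\le1$, provided $a\ge a_0(n,\theta_1,\rho,r)$. Taking $y=0$ and $z\to0$, we then obtain for the original function
\[
|Du(y_0)-q|\le\rho-\delta(e^{-a}-e^{-2a}).
\]
As $y_0$ is arbitrary, this contradicts the definition of $\rho$.

Suppose, then, that $\varphi-\Phi$ has a positive maximum at $(y,z)$. We have $\varphi\le0$ if $|y|=r$ or $\ell=0$, and $\varphi\le\delta$ if $\ell=1$. So $|y|<r$, $0<\ell<1$ and $\varphi>0$. Put $x=y+z$ and $e=z/\ell$. Below, the constants $c,c_1,c_2$ do not depend on $a$. Moving $x$ and $y$ by the same vector gives
\[
|Du(x)-Du(y)|=|\varphi_y|\le c\,aE\ell.
\]
By (A) there are $X\in\partial\mathcal C_{Du(x)}$ and $Y\in\partial\mathcal C_{Du(y)}$ that satisfy the second order conditions for a maximum in place of $D^2u(x)$ and $D^2u(y)$. Moving $x$ alone, we find
\[
X\le\frac{\rho-\varphi_\ell}{\ell}(I-e\otimes e)-\varphi_{\ell\ell}\,e\otimes e,
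\qquad\varphi_\ell>0,\quad\varphi_{\ell\ell}=E\Big(\frac{a^2}4+\frac{3a}{4\sqrt\ell}\Big).
\]
By \eqref{conep}, $|X|\le c/\ell$, and for large $a$
\[
X':=X+c_1aE\,I\in\bar{\mathcal C}_{Du(y)},\qquad X'(e,e)\le-a^2E/8 .
\]

Next move $y$ with velocity $b$ and $x$ with velocity $b+\tau e$. Then $\ell$ changes linearly, with velocity $\tau$, and so
\[
Y(b,b)\ge X(b+\tau e,b+\tau e)+\ddot\varphi .
\]
Here $\dot\varrho=\tau/(2\sqrt\ell)-4y\cdot b/r^2$ and
\[
\ddot\varphi=aE\Big(a\ell\dot\varrho^2+\frac{3\tau^2}{4\sqrt\ell}-\frac{8\tau\,y\cdot b}{r^2}-\frac{4\ell|b|^2}{r^2}\Big).
\]
Since $\tau^2\le8\ell\dot\varrho^2+c|b|^2$, we infer for large $a$ that
\begin{align*}
Y(b,b)&\ge X'(b+\tau e,b+\tau e)+aE\big(a\ell\dot\varrho^2-c\tau^2-c|b|^2\big)\\
&\ge X'(b+\tau e,b+\tau e)-c_2aE|b|^2 .
\end{align*}
Lemma \ref{proj}, applied in a basis orthonormal for $g_{Du(y)}$, now gives
\[
Y+(c_2a-ca^2)E\,I\in\bar{\mathcal C}_{Du(y)}
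\]
with $c>0$. For large $a$ this puts $Y$ in the open cone, a contradiction. Thus \eqref{calib} holds.

\emph{Step 2.} Let $s(z)=\max_{p\in K}p\cdot z$. We show that
\begin{equation}\label{asym}
u(z)=s(z)+o(|z|)\qquad(|z|\to\infty).
\end{equation}
Let $u_\infty$ be a locally uniform limit of $R^{-1}u(R\,\cdot)$ along a sequence $R\to\infty$. Take a unit vector $e_0$ and $q=-te_0$ with $t$ large. On the unit sphere $u_\infty(z)\le s(z)\le q\cdot z+\rho$, and by \eqref{calib} equality holds throughout at some point $z_t$. The second equality forces $z_t=(p-q)/|p-q|$ for some $p\in K$. So $z_t\to e_0$ as $t\to\infty$, and $u_\infty(e_0)=s(e_0)$. This proves \eqref{asym}.

\emph{Step 3.} Let $p_0+V$ be the affine hull of $K$, with $p_0$ in the relative interior of the convex hull of $K$. The function $u-p_0\cdot x$ depends only on the projection $x'$ of $x$ to $V$. By \eqref{asym}, the function
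\[
u-p_0\cdot x-\e\sqrt{1+|x'|^2}
\]
attains its minimum if $\e>0$ is small. By (A), some matrix in some $\partial\mathcal C_p$ therefore dominates a non-negative matrix of rank $\dim V$. Non-negative matrices of rank at least $k$ lie in $\mathcal C_p$, so $\dim V\le k-1$. Finally, $D^2u\ge0$ almost everywhere by Lemma \ref{cone} (i).
\end{proof}

\section{Lower order estimates}\label{S4}

In this section $N$, $F$ and $f$ are as in Theorem \ref{main}, and $\eta$ is the past directed unit normal of the slices $\{x^0=\mathrm{const}\}$. The method is that of \cite{By,G2}.

\begin{lem}\label{grad}
For all admissible $C^3$ solutions $M=\graph u\subset\bar\Omega$ of \eqref{eq} we have $\tv\le c$, where $c$ depends only on $N$, $\bar\Omega$ and the constant in \eqref{growth}.
\end{lem}

\begin{proof}
We have $u_i=e^{-\psi}\eta_i$ and $u_{ii}=-e^{-\psi}\tv\ka_i+O(\tv^2)$. Let $\lambda$ be large, and suppose that $\tv\ge2$ at a maximum point of $\log\tv-\lambda u$. There, with $\mu=\lambda e^{-\psi}$, Lemma \ref{tilt} gives
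\begin{equation}\label{crit}
\tv_i=\mu\tv\eta_i,\qquad(\ka_i+\mu\tv)\eta_i=O(\tv^2).
\end{equation}
Some $|\eta_i|$ is at least $\tv/(2\sqrt n)$, so
\begin{equation}\label{neg}
\ka_n\le-\mu\tv/2 .
\end{equation}
If $\C=\C_+$, this is already impossible. Let $F=H_k$, $k<n$.

From $\sum\hat F_i\ka_i>0$ and the Schwarz inequality we obtain
\[
\sum_{i<n}\hat F_i\ka_i^2\ge\frac{\hat F_n^2\ka_n^2}{\sum_{i<n}\hat F_i}\ge\frac{\hat F_n\ka_n^2}{n-1},
\]
i.e.\ $\hat F_n\ka_n^2\le(1-\frac1n)S$. By \eqref{crit}, $\mu|\eta_i|\le\max(-\ka_i,0)|\eta_i|/\tv+c\tv$. Hence
\[
\tv^{-2}\hat F^{ij}\tv_i\tv_j\le(1+\tfrac1{2n})\hat F_n\ka_n^2+c\tv^2T\le(1-\tfrac1{2n})S+c\tv^2T .
\]
Lemma \ref{cone} (iii) yields
\[
fT\ge H_{k-1}(\ka|n)=H_{k-1}(\ka+|\ka_n|e_n)\ge c|\ka_n|^{k-1}\ge c\tv^{k-1}.
\]
Since $|\ka_l\eta_l|\le c\lambda\tv^2$, condition \eqref{growth} now gives
\[
\Big|\sum\eta_l\hat f_l\Big|\le c\lambda\tv^{k+2}/f\le c\lambda\tv^3T.
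\]
Inserting these estimates and Lemma \ref{tilt}, we arrive at
\[
0\ge\hat F^{ij}(\log\tv-\lambda u)_{ij}\ge\tfrac1{4n}S-c\lambda\tv^2T .
\]
But $S\ge T\ka_n^2/n\ge c\lambda^2\tv^2T$ by \eqref{neg}, a contradiction for large $\lambda$. Thus $\tv\le2$ at the maximum point.
\end{proof}

\section{A priori estimates in the $C^2$-norm}\label{S5}

Let the assumptions of Theorem \ref{est} hold. By \eqref{ST}, $T$ is bounded below by a positive constant. Put
\[
\LL\phi=\hat F^{ij}\phi_{ij}-\sum b_l\phi_l,\qquad b_l=\hat f_{\nu^\beta}x_l^\beta .
\]

\begin{lem}\label{ineqs}
Wherever $\ka_1\ge1$ we have, for each $p$,
\begin{align}
\LL h_{pp}&\ge-\hat F^{ij,rs}h_{ij;p}h_{rs;p}-c\ka_1(S+T),\label{Lh}\\
\LL\tv&\ge\tfrac\theta2S-cT,\qquad\LL\chi\ge c_0T-c .\label{Lv}
\end{align}
\end{lem}

\begin{proof}
Differentiating $\hat F=\hat f$ twice, we get
\[
\hat F^{ij}h_{ij;pp}+\hat F^{ij,rs}h_{ij;p}h_{rs;p}=\sum b_lh_{pp;l}+O(\ka_1^2).
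\]
Now \eqref{Lh} follows from \eqref{codazzi} and $\ka_1\le S/\e_0$. The inequality for $\tv$ follows from Lemma \ref{tilt}, because $-\sigma\tv\ge\theta$ and $\sum\eta_l\hat f_l=-\sum b_l\tv_l+O(1)$. The one for $\chi$ follows from the Gau{\ss} formula.
\end{proof}

For $\lambda,\mu\ge1$ and $0<\e\le1$ we consider
\[
W=\log Q+\lambda\tv+\mu\chi,\qquad Q=\ka_1+\e(H+|h|).
\]
Note that $\ka_1\le Q\le c\ka_1$. With $\ka_1$ in place of $Q$, this is the test function of \cite{G1}. The term $|h|$ makes the sublevel sets of $Q$ strictly convex, which is essential in the next lemma, and $H$ keeps $Q$ monotone.

\begin{lem}\label{almost}
Fix $\lambda,\mu,\e$. Let $M^j$ be hypersurfaces as in Theorem \ref{est}, with right-hand sides obeying uniform bounds, and let $p_j\in M^j$ be a maximum point of $W$. If $\Lambda_j=Q(p_j)\to\infty$ and $\ka(p_j)/\Lambda_j\to\ka^0$, then $0\ne\ka^0\in\partial\C\cap\bar\C_+$.
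\end{lem}

\begin{proof}
Clearly $Q(\ka^0)=1$ and $F(\ka^0)=0$. So we need only consider $F=H_k$, $k<n$, and exclude $\ka_n^0<0$. Put $\bar\ka=\ka/\Lambda_j$. By maximality, $|\bar\ka|\le c$ on all of $M^j$, and $H_k(\bar\ka)\to0$ uniformly.

\emph{Step 1.} Take normal coordinates $(x,t)$ at $p_j$ with $\partial_t=-\sigma\eta$ at $p_j$, and dilate by $\Lambda_j$. The metrics converge smoothly to $|dx|^2+\sigma dt^2$. The hypersurfaces are closed and $\theta\le\sigma\langle\nu,\eta\rangle\le\theta^{-1}$. Hence the sheet through the origin is the graph of a function $u^j$ on a ball whose radius tends to infinity, with $|Du^j|\le\theta_1$ and $|D^2u^j|\le c$, where $\theta_1<1$ if $\sigma=-1$. Moreover, $\ka[u^j]-\bar\ka\to0$ locally uniformly.

A subsequence converges in $C^1_{\rm loc}$ to some $u\in C^{1,1}_{\rm loc}(\R^n)$. By (B), applied to \eqref{gaussmap}, $H_l(\bar\ka)$ converges weakly to $H_l(\ka[u])$ for every $l$. Thus $\ka[u]\in\partial\C_k$ almost everywhere. Theorem \ref{liou} gives $H_{k+1}(\ka[u])=0$, and therefore
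\begin{equation}\label{weak}
\int_BH_{k+1}(\bar\ka)\,dx\to0\qquad\text{for every ball }B\subset\R^n.
\end{equation}

\emph{Step 2.} Suppose that $\ka_n^0<0$. The identity
\[
(k+1)H_{k+1}=HH_k-\sum H_{k-1}(\ka|i)\ka_i^2
\]
shows that $H_{k+1}(\bar\ka)\le o(1)$ everywhere. Together with Lemma \ref{cone} (ii), it also provides a neighbourhood $\mathcal U$ of $\ka^0$ such that
\begin{equation}\label{nondeg}
\bar\ka\in\mathcal U\ \Longrightarrow\ \hat F_1\ge c_1T\quad\text{and}\quad H_{k+1}(\bar\ka)\le-c_1
\end{equation}
for some $c_1>0$. We shall see that $\bar\ka\in\mathcal U$ on at least half of a fixed ball. This contradicts \eqref{weak}.

Define
\[
\tilde Q(\ka)=\sum\alpha_p\ka_p,\qquad\alpha_p=\delta_{1p}+\e(1+\ka_p^0/|\ka^0|),
\]
so that $\alpha_1\ge\dots\ge\alpha_n\ge0$. Then $Q-\tilde Q=\e(|\ka|-\ka\cdot\ka^0/|\ka^0|)$ is non-negative and vanishes only on the ray through $\ka^0$. By compactness there is $\delta_0>0$ such that
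\begin{equation}\label{pinch}
1-\delta_0\le\tilde Q(\bar\ka)\le Q(\bar\ka)\le1+\delta_0\ \Longrightarrow\ \bar\ka\in\mathcal U.
\end{equation}
In the dilated coordinates $\lambda\tv+\mu\chi$ is uniformly Lipschitz. As $W$ is maximal at the origin, $Q(\bar\ka)\le1+c_2\rho$ in $B_\rho$ for $\rho\le1$. Let $c_2\rho\le\delta_0$ and put
\[
\phi=1+c_2\rho-\tilde Q(\bar\ka)\ge0\quad\text{in }B_\rho.
\]
Then $\phi(0)=c_2\rho+o(1)$, and $\bar\ka\in\mathcal U$ wherever $\phi<\delta_0$.

At a point where $\phi<\delta_0$, extend an eigenframe of $h$ to an orthonormal frame $(e_p)$ whose covariant derivatives vanish at that point. Since the $\alpha_p$ are ordered, $\sum\alpha_ph(e_p,e_p)$ touches $\tilde Q$ from below. By \eqref{Lh} and the concavity of $\hat F$, at that point
\[
\LL\sum\alpha_ph(e_p,e_p)\ge-c\Lambda_j^3T.
\]
By \eqref{nondeg}, the operator $\LL/(\Lambda_j^2T)$ is uniformly elliptic there in the dilated coordinates, and its coefficients are bounded. Hence $\min(\phi,\delta_0)$ is a viscosity supersolution as in (C) in all of $B_\rho$, with constants independent of $j$ and $\rho$. We conclude that
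\[
|\{\phi\ge\delta_0\}\cap B_{\rho/2}|\le c\,\big((\rho+o(1))/\delta_0\big)^p\,|B_{\rho/2}| .
\]
If $\rho$ is fixed small enough, the right-hand side is at most $\frac12|B_{\rho/2}|$ for all large $j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est}]
We shall fix $\lambda$ and $\mu$, then $\delta=(\lambda+\mu)^{-2}$, and then $\e$, all in terms of the data. The constants $c$ below do not depend on these parameters.

If the theorem fails, there is a sequence as in Lemma \ref{almost}. By that lemma and Lemma \ref{conc}, the following hold at $p_j$ for large $j$: the inequality \eqref{concineq}, the bound $\ka_1-\ka_n\le2\ka_1$, and $\delta\ka_1^2\ge1$. We compute at this point.

Extend $e_1$ to a vector field $X$ with $\nabla_lX=\frac1{2\ka_1}\sum_{i>1}h_{1i;l}e_i$ at $p_j$. The function $\tilde\ka=h(X,X)/|X|^2$ touches $\ka_1$ from below, and $\tilde\ka_l=h_{11;l}$. Furthermore,
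\[
\tilde\ka_{ll}=h_{11;ll}+\sum_{i>1}\Big(\frac2{\ka_1}-\frac{\ka_1-\ka_i}{2\ka_1^2}\Big)h_{1i;l}^2\ge h_{11;ll}+\frac1{\ka_1}\sum_{i>1}h_{1i;l}^2 .
\]
We replace $\ka_1$ by $\tilde\ka$ in $Q$; then $W$ is $C^2$ and still has a maximum at $p_j$. Put $\xi_i=h_{ii;1}$. By \eqref{second},
\[
-\hat F^{ij,rs}h_{ij;1}h_{rs;1}\ge-\hat F_{ij}\xi_i\xi_j+\frac1{\ka_1}\sum_{i>1}(\hat F_i-\hat F_1)h_{1i;1}^2 .
\]
In $\sum_l\hat F_l\sum_{i>1}h_{1i;l}^2$ we keep the terms with $l=1$ and $l=i$. Then \eqref{Lh} gives
\[
\LL\tilde\ka\ge-\hat F_{ij}\xi_i\xi_j+\frac1{\ka_1}\sum_{i>1}\hat F_i\,(h_{1i;i}^2+h_{1i;1}^2)-c\ka_1(S+T).
\]
By the Codazzi equation, $h_{1i;i}^2\ge(1-\delta)\xi_i^2-c/\delta$ and $h_{1i;1}^2\ge(1-\delta)h_{11;i}^2-c/\delta$. Applying \eqref{concineq}, we obtain
\begin{equation}\label{Lk}
\LL\tilde\ka\ge\frac{1-2\delta}{\ka_1}\sum_l\hat F_lh_{11;l}^2-c\ka_1(S+T).
\end{equation}

Next let $P_l$ be the component of $\nabla_lh$ orthogonal to $h$. The derivatives $1+\ka_p/|h|$ of $H+|h|$ lie in $[0,2]$. So \eqref{Lh} and the concavity of $\hat F$ yield
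\begin{equation}\label{LR}
\LL(H+|h|)\ge\frac1{|h|}\sum_l\hat F_l|P_l|^2-c\ka_1(S+T).
\end{equation}
Since $|h|\le c\ka_1$, we have $|\nabla_lh|\le c(|h_{11;l}|+|P_l|)$, and thus
\[
Q_l^2\le(1+\delta)h_{11;l}^2+c\e^2\delta^{-1}(h_{11;l}^2+|P_l|^2).
\]
Choose $\e$ to be a sufficiently small multiple of $\delta$. Then
\[
(1-4\delta)\frac{Q_l^2}Q\le\frac{1-2\delta}{\ka_1}h_{11;l}^2+\frac\e{|h|}|P_l|^2 ,
\]
and \eqref{Lk}, \eqref{LR} combine to
\[
\LL\log Q\ge-4\delta\sum_l\hat F_l(Q_l/Q)^2-c(S+T).
\]
As $DW=0$, we have $|Q_l|/Q\le c(\lambda+\mu)(1+|\ka_l|)$. By the choice of $\delta$ it follows that $\LL\log Q\ge-c(S+T)$. Adding \eqref{Lv}, we find
\[
0\ge\LL W\ge(\tfrac\theta2\lambda-c)S+(c_0\mu-c\lambda-c)T-c\mu .
\]
Fix $\lambda$ and then $\mu$ so that both brackets are at least $1$. Then $\e_0\ka_1\le S\le c\mu$ at $p_j$, which contradicts $\Lambda_j\to\infty$.
\end{proof}

\section{Existence of a solution}\label{S6}

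We prove Theorem \ref{main}. For admissible solutions in $\bar\Omega$, Lemma \ref{grad} and Theorem \ref{est} bound $\tv$ and $|h|$. Since $F$ vanishes on $\partial\C$, the principal curvatures stay in a compact subset of $\C$. The equation is therefore uniformly elliptic and concave, and the Evans--Krylov and Schauder estimates apply.

The resulting $C^{2,\alpha'}$ bound, for some $\alpha'>0$, depends on $f$ only through \eqref{growth} and local $C^2$ bounds for $\log f$. We may thus multiply $f$ by a function that is close to $1$, larger than $1$ on $M_1$ and smaller than $1$ on $M_2$, then smooth it, and pass to the limit at the end. The limit is of class $C^{4,\alpha}$ by Schauder theory. So we assume that $f$ is smooth and that both barrier inequalities hold with a uniform positive margin.

We first construct an adapted time function. Choose a smooth $u_0$ with $u_1<u_0<u_2$, so close to $u_2$ in $C^2$ that its graph is a strict upper barrier. The function $d=x^0-u_0$ has a past directed time-like gradient on some set $\{|d|\le\delta\}$. Let $\beta$ be smooth and non-decreasing, with $\beta(s)=s$ near $0$ and $\beta'(s)=0$ for $|s|\ge\delta$. Then
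\[
\tau=\beta(d)+\e x^0
\]
has a time-like gradient everywhere. If $\e,t_0>0$ are small, then $\tau<-t_0$ on $M_1$, and the level sets $\{\tau=t\}\cap\bar\Omega$, $|t|\le t_0$, are graphs in $\Omega$ and strict upper barriers. Let $\Omega'=\Omega\cap\{\tau<t_0\}$.

Let $f_*>0$ be a smooth function on $\bar\Omega$ that agrees on $\{|\tau|\le t_0\}$ with the value of $F$ on the level sets. Put $f_0=f_*e^{-\gamma\tau}$. For large $\gamma$ we have:
\begin{itemize}
\item the level sets with $0<t\le t_0$ satisfy $F>f_0$;
\item $M_1$ and the level sets with $t<0$ satisfy $F<f_0$ at their admissible points.
\end{itemize}
Comparison at the maximum and the minimum of $\tau$ shows that $\{\tau=0\}$ is the only admissible graph in $\bar\Omega'$ with $F=f_0$. For large $\gamma$ the linearization there is invertible, because its zero order coefficient has the sign required by the maximum principle.

Now consider the equations $F=sf+(1-s)f_0$, $0\le s\le1$. The boundary components of $\Omega'$ are strict barriers for all of them, so no admissible solution in $\bar\Omega'$ touches $\partial\Omega'$. The a priori estimates are uniform in $s$. Let $\mathcal O\subset C^{4,\alpha}(\so)$ consist of the admissible graphs in $\Omega'$ for which $\tv$, $|u|_{4,\alpha}$ and $1/\operatorname{dist}(\ka,\partial\C)$ are smaller than a large constant. No solution lies on $\partial\mathcal O$, and the degree (D) is $\pm1$ for $s=0$. Hence there is a solution for $s=1$. \qed

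\section{Counterexamples}\label{S7}

Both parts of Theorem \ref{sharp} follow by constructing a singular solution which every regular solution would have to coincide with. We write $t=x^0$.

\begin{lem}\label{rigid}
Let $N=\R\times\so$ be conformal to a product $-dt^2+\sigma_{ij}(x)dx^idx^j$. Let $Z\subset\so$ be closed and non-empty, and $U\in C^1(\so)\cap C^\infty(\so\setminus Z)$ with $|DU|<1$. Put $M(\tau)=\graph(\tau-U)$. Suppose that there are $\tau_0>0$ and a smooth $f_1>0$ on $N$ with the following properties.
\begin{enumerate}
\item[(a)] For $|\tau|\le\tau_0$, $M(\tau)$ is admissible off $Z$, and $\tau(F-f_1)\ge0$ there.
\item[(b)] No $C^2$ function touches $-U$ from below at a point of $Z$. If an admissible graph touches $M(\tau)$, $\tau<0$, from above at a point over $Z$, then it satisfies $F\le f_1$ at that point.
\item[(c)] There is a smooth $U_1$ with $|U_1-U|<\tau_0/2$ such that $M_2=\graph(\tau_0/2-U_1)$ is space-like and admissible.
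\end{enumerate}
Then there is a smooth $f>0$ for which $M_1=\graph(-\tau_0/2-U_1)$ and $M_2$ are barriers, while no admissible $C^2$ graph between them solves $F=f$.
\end{lem}

\begin{proof}
Take a smooth function $\vartheta$ having everywhere the same sign as $t+U$, and put $f=f_1e^{-a\vartheta}$. For large $a$ the $M_i$ are barriers. Let $\graph u$ be a solution between them.

If $\tau=\max(u+U)>0$, then by (b) the contact with $M(\tau)$ occurs off $Z$, and there $F\ge f_1>f$ by (a). If $\tau=\min(u+U)<0$, then (a) or (b) gives $F\le f_1<f$ at the point of contact. Both are impossible. Hence $u=-U$, which contradicts (b).
\end{proof}

Multiplying the metric by $e^{2\psi}$ changes $\ka_i$ into $e^{-\psi}(\ka_i+\nu(\psi))$, where $\nu$ is the old unit normal. If $U$ depends on one variable, we write $P=U'/\sqrt{1-U'^2}$.

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) The local model is of Pogorelov--Urbas type, cf.\ \cite{U2}. Let $\so=T^{k-1}\times S^1\times T^{n-k}$, with coordinates $(x',y,z)$, and let $Z=\{x'=0\}$. Choose a metric on $\so$ which, for $\rho=|x'|\le3\rho_0$, equals $|dx'|^2+e^{\rho^2}dy^2+|dz|^2$. In that region define $U(\rho)$ by $U(0)=0$ and $P=\rho^{1-2/k}$. Extend $U$ so that it is smooth and positive off $Z$, with $|DU|<1$.

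In the product metric and for $0<\rho\le3\rho_0$, the non-zero principal curvatures of $M(\tau)$ are $P'$, $\rho P$, and $P/\rho$ with multiplicity $k-2$. So $M(\tau)$ is admissible there, and $H_k=1-2/k$. Now multiply the metric by $e^{2\psi}$, where
\[
\psi=-a\zeta\cdot(t+U)-\varphi(t).
\]
Here $\zeta\ge0$ is a smooth function on $\so$ that vanishes for $\rho\le\rho_0$ and equals $1$ outside $\{\rho<2\rho_0\}$. The function $\varphi$ is smooth, vanishes for $t\le0$, and has $\varphi'>0$ for $t>0$.

For large $a$ the hypersurface $M(0)$ is admissible off $Z$. Its curvature $H_k$ is constant near $Z$, and so defines a smooth function $f_*>0$ on $\so$. Over $\{0<\rho<\rho_0\}$ the hypersurfaces $M(\tau)$ satisfy $H_k\ge f_*$, with equality for $\tau\le0$. Outside $\{\rho<\rho_0\}$ they are admissible for small $|\tau|$, and $|\log(H_k/f_*)|\le c|\tau|$. Thus (a) holds with
\[
f_1=f_*e^{-c\zeta_1(t+U)},
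\]
where $\zeta_1\ge0$ is smooth, vanishes near $Z$ and equals $1$ outside $\{\rho<\rho_0\}$.

The first part of (b) holds because $U/\rho^2\to\infty$ as $\rho\to0$. Suppose a graph touches $M(\tau)$, $\tau<0$, from above over $Z$. Near that point $\psi=0$, and $Z$ is totally geodesic. So the graph has $h\le0$ on the $(n-k+1)$-dimensional tangent space of $Z$, and it is not admissible.

For (c), replace $P$ on a tiny interval $[0,\rho_1]$ by a smooth increasing function that is linear near $0$, and let $U_1$ be the corresponding function that equals $U$ outside $\{\rho<\rho_1\}$. Over $\{\rho\le\rho_1\}$ the hypersurface $M_2$ is convex in the product metric and lies in $\{t>0\}$, where $\nu(\psi)>0$. Hence it is strictly convex there. Elsewhere it coincides with $M(\tau_0/2)$.

(ii) We may assume that $d_0=1$. Then $G(s)=F(s,1,\dots,1)$ is a diffeomorphism of $(0,\infty)$ onto a bounded interval $(0,L)$. Let $\so$ be a flat torus, and give $N$ the metric $e^{-2t}(-dt^2+|dx|^2)$. The time slices are strictly convex, so every compact set carries a strictly convex function, cf.\ \cite[Lemma 2.7]{G1}.

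For $U=U(x^1)$ and $\tv=\sqrt{1+P^2}$, the principal curvatures of $M(\tau)$ are
\[
e^t(P'+\tv,\tv,\dots,\tv).
\]
Near $x^1=0$ define $P$ by
\[
P'=\tv\,\big(G^{-1}(L/\tv)-1\big),\qquad P(0)=0 .
\]
The right-hand side is an even function of $P$ that tends to $+\infty$ as $P\to0$. Separation of variables gives a continuous odd solution, smooth for $x^1\ne0$, with $P/x^1\to\infty$ as $x^1\to0$. Choosing the period of the torus large, extend $P$ to an odd periodic function which is smooth off $Z=\{x^1=0\}$ and satisfies $P'>-1$. Then $U$ is periodic.

All $M(\tau)$ are strictly convex off $Z$. On them $F=e^tf_*(x^1)=:f_1$, where $f_*=L$ near $Z$. This is (a). The first part of (b) holds because $U-U(0)$ is not $O((x^1)^2)$. A strictly convex graph touching $M(\tau)$ from above over $Z$ has at least $n-1$ principal curvatures $\le e^t$ at that point, so $F<Le^t=f_1$ there. Finally, (c) follows by replacing $P$ near $0$ by a smooth, odd, increasing function.
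\end{proof}

\end{document}
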